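# On Kähler Lattices with Infinite Centre

Claude

*Autonomous unpublished manuscript*

## §1. Introduction

Much attention has been paid to the question of which lattices in simple Lie groups are fundamental groups of compact Kähler manifolds (see for instance [ABCKT], [Si], [To], [Re], [KKM]). For Lie groups with infinite centre, all the results we know of are negative. In this paper we construct projective surfaces whose fundamental groups are, up to a finite kernel, lattices in the universal covering group of $SU(p,q)$.

Let $\mathbf G$ be a linear simple Lie group of Hermitian type, with bounded symmetric domain $\mathcal D$. The universal covering $\widetilde{\mathbf G}\to\mathbf G$ has infinite kernel. As a central extension, its real class is a non-zero multiple of the Kähler class $\kappa\in H^2(\mathbf G,\mathbb R)$.

*Definition:* A group is a *lattice in $\widetilde{\mathbf G}$ up to a finite kernel* if it has a homomorphism to $\widetilde{\mathbf G}$ whose kernel is finite and whose image is a lattice.

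The class $\kappa$ pulls back to zero on such a group. On the other hand, if $X$ is compact Kähler, a non-constant equivariant holomorphic map $\widetilde X\to\mathcal D$ forces the pull-back of $\kappa$ to $X$ to be non-zero. The following is known:

a) Torsion-free lattices in $\mathbf G$ are projective groups if they are cocompact, or if the Baily–Borel boundary has codimension at least three [To].

b) Reznikov [Re] proved that lattices in the universal covers of $SO(2,n)$, $n$ odd, and of $Sp(4,\mathbb R)$ are not projective groups. He proved the same for cocompact lattices in the universal cover of $SU(n,1)$.

c) Carlson and Toledo conjectured that every infinite Kähler group has a finite index subgroup with non-zero second real cohomology (see [Ko], [KKM]). This would extend b) to all Hermitian groups of rank at least three. It holds for groups without property (T) [Re], and under hypotheses on a variation of Hodge structure [KKM].

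As far as we know, it has remained open whether b) extends to $SU(p,q)$, and whether $\kappa$ can vanish on a Kähler group which maps onto a Hermitian lattice. Our result is the following.

**Main Theorem:** *Let $m\ge54$ and $(p,q)=(2m,10m+3)$. There exist a smooth complex projective surface $S$ and a homomorphism*
$$\tilde\rho:\pi_1(S)\to\widetilde{SU}(p,q)$$
*whose image is a lattice and whose kernel is finite and central.*

**Corollary 1:** *The induced representation $\rho:\pi_1(S)\to SU(p,q)$ maps onto a lattice, and $\rho^*\kappa=0$. In particular, there is no $\rho$-equivariant holomorphic or antiholomorphic map $\widetilde S\to\mathcal D$.*

**Corollary 2:** *The group $\pi_1(S)$ has property (T) and its centre has rank one. Its finite index subgroups all have $H^2(\,\cdot\,,\mathbb R)=0$, so it violates the conjecture in c).*

We do not know whether the finite kernel can be removed, and we have not tried to optimize the bound on $m$.

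The representation $\rho$ is the monodromy of a family of elliptic surfaces with an automorphism of order three. It acts on an eigenspace with Hodge numbers $(m,q,m)$, and the two outer pieces make opposite contributions to $\kappa$.

Several ingredients come from earlier work. Monodromy representations of discriminant complements usually have large kernels [CT]. We reduce the kernel by two weighted blow-ups, of the kind that produces K3 tails [GPSZ], using Looijenga's description of the deformations of triangle singularities [Lo]. The passage to a general surface section is Toledo's [To]. The group theory is modelled on the centrality of $K_2$ [Mi] and on the complexes used for homological stability [Ch].

## §2. Proof of the main theorem

Set $\omega=e^{2\pi i/3}$, $R=\mathbb Z[\omega]$, and
$$N=3m+1,\qquad k=2N,\qquad n=2k-2=12m+2 .$$
A *root* is a vector of norm $2$. Its reflection is $r_\alpha(x)=x-\langle x,\alpha\rangle\alpha$. The hyperbolic plane is denoted by $\mathbb U$.

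### I. The family and the lifted monodromy

Let $V$ be the affine space of equations
$$x^2=y^3+A(w)y+B(w),\qquad A=w\,a(w^3),\quad B=b(w^3),\tag{2.1}$$
where $a=\sum a_iz^i$ has degree at most $4m$ and $b=\sum b_iz^i$ is monic of degree $k$. For $v\in V$, let $X_v$ be this affine surface and $\overline X_v$ its Weierstrass model over $\mathbb P^1$. Both carry the automorphism $\sigma(x,y,w)=(x,\omega^2y,\omega w)$.

The family unfolds $x^2=y^3+w^{6N}$ by terms of lower weight. Hence over the set $V^\circ$ of smooth members it is a fibre bundle, whose fibre is the Milnor fibre of that singularity.

Fix $v\in V^\circ$. Let $H=H_2(X_v,\mathbb Z)/H_2(X_v,\mathbb Z)^\sigma$, with $\omega$ acting as $\sigma$, and give it the Hermitian form
$$\langle u,u'\rangle=-\sum_{j=0}^2(u\cdot\sigma^ju')\,\omega^j .$$
Counting characters in the Jacobian algebra shows that $H$ has rank $2k-1=n+1$ over $R$.

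The radical of $H_2(X_v)$ comes from $H_1$ of the fibre at infinity, on which $\sigma$ acts trivially. So $H$ is non-degenerate, and $H_{\mathbb C}=H\otimes_R\mathbb C$ is an eigenspace of $\sigma$ in $H^2(\overline X_v,\mathbb C)$. Let $\rho:\pi_1(V^\circ)\to U(H)$ be the monodromy.

The forms $\eta_j=w^jdw\,dy/x$, $0\le j<3m$, are a basis of $H^{2,0}(\overline X_v)$, and $\sigma^*\eta_j=\omega^j\eta_j$. Thus $H_{\mathbb C}$ contains $m$ of the $\eta_j$ and $m$ of the $\bar\eta_j$. These span a maximal negative definite subspace $P_v$. In particular $SU(H_{\mathbb C})\cong SU(p,q)$. Let $\vartheta_v\in\det P_v$ be their exterior product, divided by its length.

Let $\mathcal E$ be the space of pairs $(P,\vartheta)$, where $P\subset H_{\mathbb C}$ is maximal negative definite and $\vartheta\in\det P$ is a unit vector. It is a circle bundle over $\mathcal D$. The lifts of the elements of $U(H_{\mathbb C})$ to the universal cover $\widetilde{\mathcal E}$ form a central extension
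$$0\to\mathbb Z\to\widetilde U\to U(H_{\mathbb C})\to1 .$$
Over $SU(H_{\mathbb C})$ this is the universal covering. The map $v\mapsto(P_v,\vartheta_v)$ is $\rho$-equivariant on the universal cover of $V^\circ$. Lifting it to $\widetilde{\mathcal E}$ gives a lift
$$\tilde\rho:\pi_1(V^\circ)\to\widetilde U .$$

We compactify $V$ by putting $b_k=t^6$ and giving $t,a_i,b_i$ the weights $1,4,6$. Let $Y_0$ be the resulting weighted projective space. A point of $Y_0$ is *good* if its Weierstrass model has only rational double points.

A point fails to be good only if the discriminant vanishes identically, or if $\operatorname{ord}A\ge4$ and $\operatorname{ord}B\ge6$ somewhere on $\mathbb P^1$. At $w=0$ this means $a_0=b_0=b_1=0$. At $w=\infty$ it means $t=a_{4m}=b_{k-1}=0$. The other cases have larger codimension. Hence the bad points have codimension at least three.

By a *disc* we mean a holomorphic disc whose punctured part lies in $V^\circ$.

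**(2.2) Lemma:**

*a) If $\ell$ bounds a disc with good centre, then $\tilde\rho(\ell)$ has finite order.*

*b) Let $\Pi\subset\pi_1(V^\circ)$ be generated by loops as in a) which act as reflections. Suppose that their roots span a $\mathbb Z$-lattice $L$ on which the form is real and non-degenerate. Then $\rho$ and $\tilde\rho$ have the same kernel on $\Pi$.*

*Proof:* a) After a base change, the disc lifts to the affine cone over $Y_0$, and the resulting family has a simultaneous resolution [Br]. Its monodromy is trivial, and the $\eta_j$ remain a basis of $H^{2,0}$ at the centre.

Normalizing $t$ to $1$ multiplies all the $\eta_j$ by one scalar $\lambda$. It multiplies their exterior product by $\lambda^m\bar\lambda^m>0$, so it does not change $\vartheta_v$. Hence $(P_v,\vartheta_v)$ extends over the disc.

b) Fix a maximal negative subspace of $L^\perp$, with a unit vector in its determinant. Add to it the complexifications of the maximal negative subspaces of $L_{\mathbb R}$, oriented coherently. This gives a contractible $\Pi$-invariant subset $\mathcal E_0\subset\mathcal E$.

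Its preimage in $\widetilde{\mathcal E}$ is $\mathcal E_0\times\mathbb Z$, and $\tilde\rho(\Pi)$ acts on the components by translations. It is generated by elements of finite order, so it fixes every component. Therefore it meets the central $\mathbb Z$ trivially. $\Box$

### II. Generators and relations

Let $W$ be the quotient of $\pi_1(V^\circ)$ by the meridians of the divisor $b_0=0$ and by the squares of the meridians of the other components of $V-V^\circ$. The relations in a) below are of the kind found in [Lö].

**(2.3) Proposition:** *The representation $\tilde\rho$ factors through $W$. The group $W$ is generated by involutions $d,s_1,\dots,s_n$, which act as the reflections in an $R$-basis $\delta,\alpha_1,\dots,\alpha_n$ of $H$. Moreover:*

*a) $\langle\alpha_i,\alpha_j\rangle=1$ if $|i-j|\in\{1,2\}$. If $|i-j|\ge3$, then $\alpha_i\perp\alpha_j$ and $s_i,s_j$ commute. Three consecutive $s_i$ generate a group $\mathfrak S_4$ which acts faithfully.*

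*b) $\delta\perp\alpha_i$ and $d$ commutes with $s_i$, for $i\ge3$.*

*c) $(ds)^3=1$ for each of the three reflections $s\in\langle s_1,s_2\rangle$.*

*Proof:* Take a base point with $a=0$, where $b$ is general with real roots $0<z_1<\dots<z_k$. Put $z_0=0$. For an interval $I=[z_i,z_j]$, move the roots in $I$ together along the real axis (to $0$, if $i=0$). We arrive at a point $v_I$. Let $W_I\subset W$ be the image of the local fundamental group of $V^\circ$ at $v_I$.

Suppose $i>0$. Then $X_{v_I}$ has one free $\sigma$-orbit of singular points, of type $x^2=y^3+\xi^{j-i+1}$. Jets of $A$ and $B$ of small order at two such points can be prescribed freely. So for the intervals used here $V$ unfolds these singularities versally, also for two disjoint intervals at once. By [Br], $W_{[z_i,z_{i+1}]}$ and $W_{[z_i,z_{i+2}]}$ are quotients of the Weyl groups of $A_2$ and $D_4$.

At $v_{[z_0,z_1]}$ the equivariant unfolding is $y^3+w^3+a_0wy+b_0$. It has an invariant node along $b_0=0$ and a free orbit of nodes along $27b_0+a_0^3=0$. So $W_{[z_0,z_1]}$ is generated by one element $d$. The groups of two disjoint intervals commute.

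The discriminant is monic in $b_0$. By the Zariski–van Kampen theorem, $\pi_1(V^\circ)$ is generated by the meridians on a general line in the $b_0$-direction. Take this line close to the one through the base point. On the latter, the singular members are reached along real paths (with small detours) by contracting the intervals $[z_i,z_{i+1}]$. Hence the groups $W_{[z_i,z_{i+1}]}$, $0\le i<k$, generate $W$, and their vanishing cycles generate $H$.

We also see that a general singular member has either one invariant node or one free orbit of nodes. In the first case the meridian acts trivially on $H$. In the second it acts as a reflection. By (2.2.a), and because the kernel of $\widetilde U\to U(H_{\mathbb C})$ is torsion-free, $\tilde\rho$ factors through $W$. The Weyl groups above therefore embed in $W$ and act faithfully.

The interval $[z_0,z_1]$ contributes one root $\delta$. Each of the other $k-1$ intervals contributes a lattice $A_2$, which we take over the positive $w$-axis. The resulting $n+1$ generators form a basis of $H$, by the rank count. The Pham–Gabrielov formula for a sum of two functions [AGV, §§2.7–2.9] shows that bases $\alpha_{2i-1},\alpha_{2i}$ of these lattices can be chosen with the Gram matrix in a). This proves a) and b).

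For c), rescale near $v_{[z_0,z_2]}$. It suffices to prove the relation in the limiting family
$$x^2=y^3+a_0wy+w^6+b_1w^3+b_0 .$$
Let $a_0<0$, and parametrize the curve $3y^2+a_0w=0$ by $w=\theta^2$, $y=\sqrt{-a_0/3}\,\theta$. With $r=\theta^3$, the free orbits of critical points become the critical points of
$$r^4+b_1r^2-c\,r+b_0,\qquad c=2(-a_0/3)^{3/2}.$$
Near the base point there are three of them, $r_1<r_2<0<r_3$. The meridian belonging to $r_2$ is $d$, and the one belonging to $r_1$ is a reflection $s\in W_{[z_1,z_2]}$.

Now increase $b_1$, keeping $0$ between these two critical values. We may cross $b_0=0$, since its meridian has been killed. The points $r_1$ and $r_2$ merge in a singularity of type $A_2$, so $(ds)^3=1$.

Finally, the symmetry $(a_0,y)\mapsto(\omega a_0,\omega^2y)$ fixes the base point and $d$. It permutes the three reflections of $W_{[z_1,z_2]}$ cyclically. $\Box$

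### III. Two more relations

Let $T$ be the space of surfaces
$$x^2=y^3+\Big(\sum_{i\le5}A_i\xi^i\Big)y+\xi^8+\sum_{i\le7}B_i\xi^i ,$$
and let $T^\circ$ be the set of smooth ones. We define two loops in $T^\circ$ by letting $u$ run around a small circle, starting from general coefficients:
$$\tau_{14}:\ (u^{16-3i}A_i,\ u^{24-3i}B_i),\qquad\quad\tau_{13}:\ (u^{20-4i}A_i,\ u^{30-4i}B_i).$$
They turn around the singularities $E_{14}$ and $E_{13}$.

**(2.4) Lemma** (cf. [Lo])**:** *The kernel of the action of $\pi_1(T^\circ)$ on the Milnor lattice of $E_{14}$ lies in the normal subgroup generated by $\tau_{13}$, $\tau_{14}$ and the squares of meridians.*

*Proof:* Let $\widehat T$ be obtained by replacing $\xi^8$ with $c^2\xi^8$, $c\in\mathbb C$. Let $\widehat T^\circ$ be the subset where $c\ne0$ and the affine surface is smooth. Its points define elliptic K3 surfaces with a fibre $IV^*$ at infinity, whose components are labelled by the choice of $c$. The Milnor lattice is the orthogonal complement of this fibre and the zero section.

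The coordinate changes $(x,y,\xi)\mapsto(\nu^3x,\nu^2y,\lambda\xi+\mu)$ act on $\widehat T$, with $c\mapsto\nu^3\lambda^{-4}c$. Acting by $(\nu,\lambda)=(c^5,c^4)$ gives a retraction $\mathrm{pr}:\widehat T^\circ\to T^\circ$.

Let $\Omega$ be a connected component of the period domain. By the Torelli theorem and the surjectivity of the period map, $\Omega$ carries the family of marked Weierstrass K3 surfaces whose fibre at infinity contains the given $E_6$. This fibre has type $IV^*$, $III^*$ or $II^*$. As $\Omega$ is contractible and Stein, the family is given by a holomorphic map $\Phi:\Omega\to\widehat T$. The set $\Omega^\circ=\Phi^{-1}(\widehat T^\circ)$ is the complement of the locally finite union of hyperplanes along which a new fibre component appears.

A loop $\ell$ in $T^\circ$ with trivial monodromy has a closed period path $\ell'$ in $\Omega^\circ$. By the Torelli theorem, $\ell$ and $\Phi\circ\ell'$ differ by a loop of coordinate changes. Such loops are generated by $(\nu,\lambda)=(u^4,u^3)$ and $(u^5,u^4)$. The map $\mathrm{pr}$ sends these to $\tau_{14}$ and to a constant loop.

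The loop $\ell'$ is a product of meridians of hyperplanes. At a general point of a hyperplane the fibres have root lattice $E_6\oplus A_1$ or $E_7$. In the first case $\Phi$ sends the meridian to a power of a meridian of the discriminant. The power is even, since the monodromy is trivial. In the second case $c=0$ and $A_5\neq0$. We then get a power of the meridian of $c=0$, which $\mathrm{pr}$ sends to $\tau_{13}$. $\Box$

We now transfer these loops to $V$. Put $v_{14}=v_{[z_1,z_8]}$. Let $\xi$ be an affine coordinate centred at the positive multiple root of $B$, such that $B=\xi^8+\cdots$. The Taylor coefficients $A_0,\dots,A_5,B_0,\dots,B_7$ are part of a system of affine coordinates on $V$ centred at $v_{14}$. Give them the weights of $\tau_{14}$, and give the remaining coordinates weight $1$.

As $u\to0$, the surface $X_{u\cdot v}$, written in the coordinates $x/u^{12},y/u^8,\xi/u^3$, converges to the member of $T$ with coefficients $A_i(v),B_i(v)$. We call this the *tail* of $v$. The tail accounts for all $14$ critical points coming from $E_{14}$. So compact subsets of $T^\circ$, once scaled down, lie in $V^\circ$.

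This defines a homomorphism $\pi_1(T^\circ)\to\pi_1(V^\circ)$. Its image is the local group at $v_{14}$, since the latter is generated by the $14$ meridians on a line in the $B_0$-direction.

Let $G$ be the quotient of $W$ by the images of $\tau_{13}$ and $\tau_{14}$. Write $G[i,j]=\langle s_i,\dots,s_j\rangle\subset G$ and $L[i,j]=\mathbb Z\alpha_i+\dots+\mathbb Z\alpha_j$. By (2.4),
$$G[1,14]\ \text{ acts faithfully on }H.\tag{2.5}$$

Let $v_{13}\in V$ be the point where $A_5$ is small and non-zero and all other coordinates vanish. Its surface has one orbit of singular points, of type $E_{13}$. At $v_{13}$ give $A_0,\dots,A_4,B_0,\dots,B_7$ the weights of $\tau_{13}$, and the other coordinates weight $1$. Tails are defined as before, using $x/u^{15},y/u^{10},\xi/u^4$.

Let $Y\to Y_0$ be the weighted blow-up of $v_{13}$ and $v_{14}$. It is a normal projective variety containing $V^\circ$. The meridians of the exceptional divisors are the images of $\tau_{13}$ and $\tau_{14}$. A point of an exceptional divisor is *good* if its tail has only rational double points. A bad tail satisfies $\operatorname{ord}A\ge4$ and $\operatorname{ord}B\ge6$ at some point. So the bad points of $Y$ still have codimension at least three.

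**(2.6) Lemma:** *If $\ell$ bounds a disc in $Y$ with good centre, then $\tilde\rho(\ell)$ has finite order. The representation $\tilde\rho$ factors through $G$.*

*Proof:* By (2.2.a) we may assume that the centre lies on an exceptional divisor. After a base change, the disc is $u\mapsto u^j\cdot v(u)$, where $v(0)$ represents the centre.

In the rescaled coordinates, the local Milnor fibres form a smoothing of the tail of $v(0)$. This tail has only rational double points, so $\ell$ acts with finite order on the Milnor lattice of $E_{13}$ or $E_{14}$. That lattice is non-degenerate, and $\ell$ acts trivially on its orthogonal complement. Hence $\rho(\ell)$ has finite order. So does $\tilde\rho(\ell)$, by (2.2.b) applied to the local group.

For $\tau_{13}$ and $\tau_{14}$ no base change is needed and the tail is smooth. Their images under $\rho$ are therefore trivial, and so are their images under $\tilde\rho$. $\Box$

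### IV. The surface

Let $G'\subset G$ be the finite index subgroup which acts trivially on $H/3H$. Then $\rho(G')$ is torsion-free and lies in $SU(H_{\mathbb C})$. Hence $\tilde\rho(G')$ is a torsion-free subgroup of $\widetilde{SU}(p,q)$.

**(2.7) Proposition:** *There is a smooth projective surface $S$ such that $\tilde\rho|_{G'}$ factors into surjections $G'\to\pi_1(S)\to\tilde\rho(G')$.*

*Proof:* Let $S_0\subset Y$ be a general linear section of dimension two. It contains only good points. It meets each divisor of $Y-V^\circ$ transversally at a general point of that divisor. By the Lefschetz theorem for smooth quasi-projective varieties [GM, II.5.1], $\pi_1(S_0\cap V^\circ)\cong\pi_1(V^\circ)$.

Let $S^\circ\to S_0\cap V^\circ$ be the finite étale cover defined by $G'$. Let $S$ be a smooth projective compactification of $S^\circ$ which maps to $S_0$.

The kernel of the surjection $\pi_1(S^\circ)\to\pi_1(S)$ is generated by boundaries of discs. By (2.6) their images under $\tilde\rho$ have finite order, so they are trivial.

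Conversely, each relator used to define $G$ is the least power of a meridian of a divisor of $Y$ which lies in $\pi_1(S^\circ)$. Every conjugate of it is thus a meridian of a curve in $S-S^\circ$, and it dies in $\pi_1(S)$. $\Box$

It remains to show that $\tilde\rho:G\to\widetilde U$ has finite kernel and that its image is a lattice. The next three subsections use only (2.3) and (2.5).

### V. Lifting Eichler transformations

For a non-degenerate even lattice $L$, let $O^\#(L)$ be the group of isometries which act trivially on $L^*/L$ and preserve the orientation of the maximal negative definite subspaces. Twelve consecutive roots $\alpha_i$ span the Milnor lattice $E_8\oplus\mathbb U^2$ of $x^2+y^3+z^7$. We use the following case of Ebeling's theorem on complete vanishing lattices.

**(2.8) Theorem** [Eb]**:** *Let $L$ be a non-degenerate even lattice spanned by a set of roots. Suppose that this set is connected under the relation $\langle\alpha,\beta\rangle=\pm1$, and that it contains twelve roots with the Gram matrix of $\alpha_1,\dots,\alpha_{12}$. Then the reflections in these roots generate $O^\#(L)$.*

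Let $B\subset G$ preserve a $\mathbb Z$-lattice $L\subset H$. A homomorphism $t:L\to G$ is *$B$-equivariant* if $t(gv)=g\,t(v)g^{-1}$ for $g\in B$.

**(2.9) Lemma:** *Let $t:L\to G$ be $B$-equivariant. Let $\alpha,\beta\in L$ and $\gamma\notin\mathbb QL$ be roots forming a chain $A_3$, with $\langle L,\gamma\rangle\subset\mathbb Z$. Let $s_\alpha,s_\beta\in B$ and $s_\gamma\in G$ lift their reflections and satisfy the Coxeter relations of $\mathfrak S_4$. Suppose that:*

*i) $B$ is generated by $s_\beta$ and by elements commuting with $s_\gamma$;*

*ii) $s_\gamma$ commutes with $t(L\cap\gamma^\perp)$.*

*Then $t$ extends to a $\langle B,s_\gamma\rangle$-equivariant homomorphism on $L\oplus\mathbb Z\gamma$.*

*Proof:* After changing signs, write $\alpha,\beta,\gamma$ as $\epsilon_1-\epsilon_2$, $\epsilon_2-\epsilon_3$, $\epsilon_3-\epsilon_4$. Since $s_\gamma$ commutes with $t(\alpha)$, we can define $t_{ij}=g\,t(\alpha)g^{-1}$ for any $g\in\mathfrak S_4$ with $g(1)=i$, $g(2)=j$. For $i,j\le3$ this is $t(\epsilon_i-\epsilon_j)$. By conjugation, $t_{ij}t_{jl}=t_{jl}t_{ij}=t_{il}$ for all distinct $i,j,l$.

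With $L_0=L\cap\gamma^\perp$ we have $L+\mathbb Z\gamma=L_0\oplus\mathbb Z\beta\oplus\mathbb Z(\beta+\gamma)$. Put $t(\beta+\gamma)=s_\gamma t(\beta)s_\gamma=t_{24}$. This commutes with $t(L_0)$ by ii), and with $t(\beta)=t_{23}$. So $t$ is a homomorphism.

By construction $t$ is equivariant for $s_\gamma$, and hence for the elements of $B$ which commute with $s_\gamma$. Finally, $s_\beta t_{24}s_\beta=t_{34}=t(\gamma)$. $\Box$

**(2.10) Corollary:** *Let $t:L[i,j]\to G$ be $G[i,j]$-equivariant, with $j\ge i+3$. If $s_{j+1}$ commutes with $t(\alpha_i)$, then $t$ extends equivariantly to $L[i,j+1]$. The same holds with the order of the indices reversed.*

*Proof:* Take the chain $\alpha_{j-3},\alpha_{j-1},\alpha_{j+1}$. The lattice $L_0$ is spanned by $\alpha_i,\dots,\alpha_{j-2}$ and $\alpha_j-\alpha_{j-1}$. The corresponding reflections commute with $s_{j+1}$, which gives i). These roots form a connected set, so they all lie in the orbit of $\alpha_i$ under those reflections. This gives ii). $\Box$

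Put
$$e=-\alpha_1+\alpha_2+\alpha_3-2\alpha_4+2\alpha_6-\alpha_7-\alpha_8+\alpha_9 ,$$
and let $e'$ be obtained by raising all indices by one. The identity
$$(1+X+2X^2+X^3+X^4)(1-X-X^2+2X^3-2X^5+X^6+X^7-X^8)=1-X^{12}$$
shows that $\langle e,\alpha_{11}\rangle=\langle e',\alpha_{12}\rangle=1$, and that all other products of $e,e'$ with the $\alpha_j$ vanish. In particular $e$ and $e'$ span an isotropic plane.

The orthogonal complement of $L[1,12]$ in $L[1,n]$ therefore has the basis
$$\alpha_{13}-e-e',\quad\alpha_{14}-e',\quad\alpha_{15},\ \dots,\ \alpha_n ,\tag{2.11}$$
whose Gram matrix is again as in (2.3.a). By induction, $L[1,n]\cong(E_8\oplus\mathbb U^2)^m\oplus A_2$. In the same way $L[27,n]$ is unimodular.

For $v\perp e$ of even norm, the Eichler transformation is
$$E(e,v)(x)=x+\langle x,e\rangle v-\langle x,v\rangle e-\tfrac12\langle v,v\rangle\langle x,e\rangle e .$$
Let $\alpha$ be a root orthogonal to $e$ and $\alpha_{11}$. Put $E=E(e,\alpha)$ and $r=r_{\alpha_{11}}$. Then $Er_\alpha=r_{\alpha-e}$, so $(Er_\alpha r)^3=1$. Since $r_\alpha$ inverts $E$ and commutes with $r$, this reads
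$$r_\alpha=E\,r\,E^{-1}\,r\,E\,r .\tag{2.12}$$

**(2.13) Proposition:** *The kernel $Z$ of $G[27,n]\to U(H)$ is central in $G$.*

*Proof:* By (2.5) and (2.8), for $v\in L[12,14]$ there is a unique $t(v)\in G[1,14]$ acting as $E(e,v)$. This defines a $G[12,14]$-equivariant homomorphism.

We apply (2.9) to the chain $\alpha_{12},\alpha_{13},\alpha_{15}$. Here $L_0$ is spanned by $\alpha_{12}$ and $\alpha_{14}-\alpha_{13}$. Use (2.8) for the roots $\alpha_1,\dots,\alpha_{12},\alpha_{14}-\alpha_{13}$, together with (2.5). It shows that $t(L_0)$ lies in the group generated by $G[1,12]$ and $s_{13}s_{14}s_{13}$. This group commutes with $s_{15}$, so $t$ extends to $L[12,15]$. Since $t(\alpha_{12})\in G[1,12]$, (2.10) extends it further to $L[12,n]$.

By (2.5) and (2.12), the identity
$$s_j=t(\alpha_j)\,s_{11}\,t(\alpha_j)^{-1}s_{11}\,t(\alpha_j)\,s_{11}$$
holds for $j=14$. Conjugation by $G[14,n]$ gives it for all $j\ge14$.

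An element of $Z$ commutes with the image of $t$, by equivariance. It commutes with $d,s_1,\dots,s_{13}$ by (2.3). So it commutes with all the generators. $\Box$

### VI. A Heisenberg group

In this subsection and the next we work in $\overline G=G/Z$. There the subgroup $G[27,n]$ acts faithfully, and it equals $O^\#(L[27,n])$. Statements (2.9) and (2.10) hold in $\overline G$ with the same proofs.

Put $M=L[n-11,n]$, $H'=M^\perp\subset H$ and $K=H'\cap L[1,n]$. By the mirror image of (2.11), a basis of $K$ consists of $\alpha_1,\dots,\alpha_{n-14}$ and the projections $\alpha'_{n-13},\alpha'_{n-12}$ of the next two roots. The reflections in these projections belong to $G[n-13,n]$.

Let $\mathcal A\subset\overline G$ be generated by $d$ and the $n-12$ reflections of this basis. These generators again satisfy (2.3), and $\mathcal A$ commutes with $G[n-11,n]$. Indeed, each new relation either lies in $G[27,n]$ or is a commutation between distant generators. In this subsection we omit the primes.

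Let $\bar e\in M$ be the mirror image of $e$. For $v\in K\cap L[27,n]$, let $t(v)\in G[27,n]$ be the element acting as $E(\bar e,v)$. The image under $t$ of the last basis vector lies in $G[n-13,n]$. So (2.10) extends $t$ to a homomorphism $K\to\overline G$, equivariant for $s_1,\dots,s_{n-12}$.

Let $K''$ be the span of the basis vectors of index at least $3$. They all lie in the orbit of the last one under $s_3,s_4,\dots$, so $d$ commutes with $t(K'')$.

**(2.14) Proposition:** *If $g\in\mathcal A$ fixes $v\in K$, then $g$ commutes with $t(v)$.*

*Proof:* We show that $t(K)$ lies in a subgroup $\mathcal N$ which is normalized by $\mathcal A$ and acts faithfully on $H$. This suffices, because $g\,t(v)g^{-1}$ and $t(v)$ have the same action.

*Step 1: finite subgroups.* By (2.3.c), $\langle\delta,\beta\rangle$ is a unit for every root $\beta\in L[1,2]$. Let $\gamma$ be one of $\alpha_3$, $\alpha_4$, $\alpha_3-\alpha_4$. The Gram matrix shows that there are orthonormal vectors $\epsilon_1,\dots,\epsilon_4$, depending on $\gamma$, with the following properties:

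- the roots of $L[1,2]+\mathbb Z\gamma$ are the $\epsilon_i-\epsilon_j$, and those of $L[1,2]$ have $i,j\le3$;
- $\gamma=\pm(\epsilon_3-\epsilon_4)$;
- $\delta$ is a unit multiple of $\epsilon_1-\omega^{\pm1}\epsilon_2$.

Put $F=\langle d,s_1,s_2\rangle$ and $F_\gamma=\langle F,s_\gamma\rangle$. They act as the monomial groups $G(3,3,3)$ and $G(3,3,4)$, of orders $54$ and $648$.

These actions are faithful. Indeed, (2.3.c) makes $F$ a quotient of the affine Weyl group of $A_2$ by the cubes of its translations, so $|F|\le54$. The diagonal matrices in $F$ give an equivariant homomorphism $\sum n_i\epsilon_i\mapsto\operatorname{diag}(\omega^{n_i})$ on $L[1,2]$. By (2.9) it extends to $L[1,2]+\mathbb Z\gamma$, so $|F_\gamma|\le27\cdot24$.

The *roots of $F_\gamma$* are the vectors $u\epsilon_i-u'\epsilon_j$, with $i\ne j$ and $u^3=u'^3=1$. We call $\{i,j\}$ the support. They form one orbit. The stabilizer of $\gamma$ is generated by $d$ and the reflection in $\epsilon_1-\epsilon_2$, and both commute with $t(\gamma)$. Hence $t$ extends $F_\gamma$-equivariantly to these roots. On the roots of $F$, which form the orbit $F\alpha_1$, the extension does not depend on $\gamma$.

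For distinct $i,j,l$, conjugation by a diagonal matrix gives
$$t(u\epsilon_i-u'\epsilon_j)\;t(u'\epsilon_j-u''\epsilon_l)=t(u\epsilon_i-u''\epsilon_l),\tag{2.15}$$
and the two factors commute. Splitting $t(u_1\epsilon_1-u_2\epsilon_2)$ at $u_3\epsilon_3$ then shows that roots with disjoint supports have commuting images.

*Step 2: the homomorphisms $t_j$.* Let $j\in\mathbb Z/3$. The lattice $L[1,4]$ is $D_4$, and each of its roots lies in one of the three lattices $L[1,2]+\mathbb Z\gamma$. The stabilizer of $\alpha_1$ in the Weyl group $G[1,4]$ is generated by reflections. Each of them lies in some $F_\gamma$, and so commutes with $t(\omega^j\alpha_1)$.

Thus $\alpha_1\mapsto t(\omega^j\alpha_1)$ extends to an equivariant map $t_j$ on the roots of $D_4$, which agrees with $\beta\mapsto t(\omega^j\beta)$. Any two roots can be moved into one lattice $L[1,2]+\mathbb Z\gamma$. By (2.15), $t_j$ is therefore the restriction of a homomorphism on $L[1,4]$.

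The element $t(\omega^j\alpha_1)$ is an $F$-conjugate of $t(\alpha_1)$, so it commutes with $s_i$ for $i\ge5$. By (2.10), $t_j$ extends to an equivariant homomorphism on $K$. It lifts $v\mapsto E(\bar e,\omega^jv)$.

The elements $d$ and $t(\omega^i\delta)$ commute with $s_3$, $s_4$ and $t_j(\alpha_3)$, by Step 1. They also commute with $s_5,s_6,\dots$. Hence they commute with $t_j(K'')$.

*Step 3: commutators.* The lattice $K\cap\alpha_1^\perp$ is spanned by the roots of $D_4$ orthogonal to $\alpha_1$, together with the $\alpha_b$, $b\ge5$. The element $t_i(\alpha_1)$ commutes with $t_j$ of the former, by Step 1. The latter are images of $\alpha_4$ under $\langle s_4,s_5,\dots\rangle$, which fixes $\alpha_1$. So $t_i(\alpha_1)$ commutes with $t_j(K\cap\alpha_1^\perp)$. By conjugation, the same holds for every $\alpha_a$.

Consider $[t_i(\alpha_a),t_j(\alpha_b)]$ for pairs with $\langle\alpha_a,\alpha_b\rangle=1$. By the above, it is unchanged when only $a$, or only $b$, is varied. The graph of such pairs is connected and contains a triangle. So the commutator is a single element $c_{ij}$.

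We can compute $c_{ij}$ with a pair $(a,b)$ far from any given generator. Hence it commutes with $\mathcal A$ and with all $t_l(K)$ and $t(\omega^l\delta)$. Conjugation by the scalar $\omega\in F$ gives $c_{ij}=c_{i+1,j+1}$. Also $c_{ii}=1$ and $c_{ji}=c_{ij}^{-1}$. So all the $c_{ij}$ are powers of $c=c_{01}$.

Let $\mathcal N$ be generated by the $t_j(K)$ and the $t(\omega^j\delta)$. Use the coordinates belonging to $\gamma=\alpha_3$. In them $\delta,\alpha_1,\alpha_2$ have three different supports.

Two roots $\beta,\beta'$ of $F$ with different supports are carried by $F_\gamma$ to unit multiples of $\alpha_1,\alpha_2$. Hence $t(\beta)$ and $t(\beta')$ commute modulo $\langle c\rangle$, and $s_\beta\,t(\beta')s_\beta=t(\beta')\,t(u\beta)$ for some unit $u$. Two proportional roots are carried to multiples of $\alpha_1$, so their images also commute modulo $\langle c\rangle$. Together with Step 2, this shows that $\mathcal A$ normalizes $\mathcal N$ and that $\mathcal N/\langle c\rangle$ is abelian.

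*Step 4: the relation $1+\omega+\omega^2=0$.* Write $\mathcal N/\langle c\rangle$ additively. Put $\pi=t_0+t_1+t_2$ on $K$, and $\pi(\delta)=\sum_jt(\omega^j\delta)$. By (2.15),
$$\sum_jt(\omega^j\epsilon_1-\omega^{j+i}\epsilon_2)=\sum_jt(\omega^j\epsilon_1-\epsilon_3)+\sum_jt(\epsilon_3-\omega^j\epsilon_2).$$
The right-hand side does not depend on $i$. Hence $\pi(\delta)=\pm\pi(\alpha_1-\alpha_2)$.

Now $s_4$ fixes $\pi(\delta)$, and it sends $\alpha_1-\alpha_2$ to $\alpha_1-\alpha_2+\alpha_4$. So $\pi(\alpha_4)=0$. By equivariance $\pi$ vanishes on $K$, and then $\pi(\delta)=0$.

It follows that $\mathcal N/\langle c\rangle$ is generated by $2(n-11)$ elements. The elements of $\mathcal N$ act, modulo $R\bar e$, as $x\mapsto x+\langle x,\bar e\rangle v$ with $v\in H'$. This gives a surjection $\mathcal N/\langle c\rangle\to H'$. Since $H'$ is free of rank $2(n-11)$ over $\mathbb Z$, it is an isomorphism.

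Finally, $c$ acts as $x\mapsto x\pm(\omega-\bar\omega)\langle x,\bar e\rangle\bar e$, which has infinite order. So $\mathcal N$ acts faithfully. $\Box$

### VII. The kernel of the monodromy

**(2.16) Lemma:**

*a) If a Hermitian $R$-lattice contains $\mathbb U^r$, then the orthogonal complement of any $j$ vectors contains $\mathbb U^{r-2j}$.*

*b) $\mathcal A$ acts transitively on the isometric embeddings of $M$ into $H'$, and on those of $M\oplus M$.*

*Proof:* a) Let $(u_i,u_i')$ be the hyperbolic pairs. Elementary matrices act on the span of the $u_i$, and contragrediently on the span of the $u_i'$. Since $R$ is Euclidean, we can make all the $u_i$-coordinates of a vector vanish except the first. We can then make all its $u_i'$-coordinates vanish except the first two. Now repeat with the next vector.

b) For a hyperbolic pair $(u,u')$ in $H'$, let $T_u$ be the group of the transformations
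$$x\mapsto x+\langle x,u\rangle v-\langle x,v\rangle u-\mu\langle x,u\rangle u,$$
where $v\perp u,u'$ and $\mu\in R$ satisfies $\mu+\bar\mu=\langle v,v\rangle$. It acts transitively on the isotropic vectors whose product with $u$ is $1$.

The image of $\mathcal A$ contains $O^\#(K)$, by (2.8). We claim that it contains $T_u$ whenever $u,u'\in K$. The group $O^\#(K)$ is transitive on such pairs by Eichler's criterion, so we may assume $u,u'\in L[27,38]$.

The vectors $v$ which occur in the image of $\mathcal A$ form a group. This group contains $K_u=K\cap\{u,u'\}^\perp$, and it is stable under $F$ and $O^\#(K_u)$. So it contains $R\delta$ and $R\alpha_1$. It also contains $RK_u$, because the orbit of $\alpha_1$ spans $K_u$. Thus every $v$ occurs, and commutators give every $\mu$. This proves the claim.

Write $K\supset\mathbb U^r$ with $r=2m-2$. The groups $T_{u_i},T_{u_i'}$ contain the elementary matrices used in a). Let $(x,x')$ be a hyperbolic pair in $H'$. We can make $x$ orthogonal to $u_r$ and $u_r'$. An element of $T_{u_r'}$ then sends it to $x+u_r'$, and an element of $T_{u_r}$ sends this to $u_r'$. Finally $T_{u_r'}$ moves the second vector to $u_r$. By induction, $\mathcal A$ is transitive on the embeddings of $\mathbb U^j$ for $j\le r-2$.

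Now $M\oplus M(-1)\cong\mathbb U^{12}$. By a), every embedding of $M$ or of $M\oplus M$ extends to an embedding of $\mathbb U^{12}$ or $\mathbb U^{24}$. $\Box$

**(2.17) Proposition:** *The kernel of $\rho:\overline G\to U(H)$ is central, and the image $\Gamma$ has finite index.*

*Proof:* Let $\mathcal X$ be the flag complex whose vertices are the isometric embeddings $M\to H$, two of them being adjacent if their images are orthogonal. We have $H\supset\mathbb U^{2m}$ and $2m-96\ge12$. So by (2.16.a), any four vertices have a common neighbour. Hence $\mathcal X$ is connected, every loop of length at least five can be shortened, and shorter loops can be coned off. Thus $\mathcal X$ is simply connected.

Let $\iota_1,\iota_2,\iota_3$ be the obvious embeddings with images $M$, $M_2=L[27,38]$ and $M_3=L[41,52]$. Let $h\in G[27,n]$ exchange $\iota_1$ and $\iota_2$, and act trivially on $(M\oplus M_2)^\perp$. It exists by (2.8), because exchanging two negative planes preserves the orientation. In the same way, let $h'\in\mathcal A\cap G[27,n]$ exchange $\iota_2$ and $\iota_3$. By faithfulness,
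$$h^2=h'^2=(hh')^3=1 .$$

We need two facts about $h$.

First, $\mathcal A$ and $h$ generate $\overline G$. Indeed, for $i\ge n-13$ the element $hs_ih\in G[27,n]$ is the reflection in a root of $K\cap L[27,n]$. By (2.8) it lies in $\mathcal A$.

Second, the stabilizer of $\iota_2$ in $\mathcal A$ commutes with $h$. By (2.14), it commutes with the subgroup of $G[27,n]$ generated by $G[n-11,n]$ and $t(M_2)$. By the mirror image of (2.12), this subgroup contains the reflections in $\alpha$ and $\alpha-\bar e$ for every root $\alpha\in M_2$. By (2.8) it contains $O^\#(M\oplus M_2)$, and hence $h$.

Make $\overline G/\mathcal A$ into a graph with edges $\{g\mathcal A,gh\mathcal A\}$. It is connected, by the first fact. Map it to $\mathcal X$ by $g\mathcal A\mapsto g\iota_1$. This map is bijective on the neighbours of each vertex: it is surjective by (2.16.b), and injective by the second fact.

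The triangle $(\iota_1,\iota_2,\iota_3)$ lifts to the closed triangle $(\mathcal A,h\mathcal A,h'h\mathcal A)$, because $hh'h\mathcal A=h'h\mathcal A$. By (2.16.b), every triangle lifts. We have obtained a connected covering of $\mathcal X$, so $\overline G/\mathcal A$ maps bijectively onto the vertices.

In particular, $\ker\rho\subset\mathcal A$, so $\ker\rho$ commutes with $s_n$. Being normal, it commutes with all conjugates of $s_n$. These generate $\overline G$.

Moreover, $\Gamma$ is transitive on the vertices of $\mathcal X$. So it contains all the $U(H)$-conjugates of the infinite group $O^\#(M)$. By the normal subgroup theorem [Ma], it has finite index in $U(H)$. $\Box$

### VIII. End of the proof

Let $\Gamma_1$ be a lattice in a simple Lie group $\mathbf G$ with finite centre. Then the restriction $H^i_c(\mathbf G,\mathbb R)\to H^i(\Gamma_1,\mathbb R)$ is an isomorphism for $i$ below the real rank ([BS, Theorem C], which improves the range in [Bo]). Hence for $\Gamma$ and all its finite index subgroups,
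$$H^1(\,\cdot\,,\mathbb R)=0,\qquad H^2(\,\cdot\,,\mathbb R)=\mathbb R\kappa\ne0 .\tag{2.18}$$

Put $\widetilde\Gamma=\tilde\rho(G)$. If $\widetilde\Gamma$ met the central $\mathbb Z$ trivially, then $\widetilde U$ would split over $\Gamma$, contrary to (2.18). So $\widetilde\Gamma$ has finite index in the preimage of $\Gamma$, and it is a lattice. It is a central extension of $\Gamma$ by $\mathbb Z$, whose class is a non-zero multiple of $\kappa$. By (2.18) and the Gysin sequence,
$$H^2(\widetilde\Gamma,\mathbb R)=0,\tag{2.19}$$
and the same holds for its finite index subgroups.

By (2.2.b), $\tilde\rho(Z)=1$. So by (2.13) and (2.17) we have two central extensions
$$G\to\overline G\to\widetilde\Gamma .$$
The generators of $G$ are conjugate involutions, so $G$ has finite abelianization. Let $C$ be the kernel of the second map. There is an exact sequence
$$H_2(\widetilde\Gamma,\mathbb Z)\to C\to H_1(\overline G,\mathbb Z).$$
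Since $\widetilde\Gamma$ is finitely presented, (2.19) shows that the first group is finite. Hence $C$ is finite. Then $\overline G$ is finitely presented and $H^2(\overline G,\mathbb R)=0$, and the same argument shows that $Z$ is finite.

Thus $\tilde\rho$ has finite kernel on $G$. By (2.7), $\pi_1(S)$ maps with finite kernel onto the lattice $\tilde\rho(G')\subset\widetilde{SU}(p,q)$. Passing to the finite étale cover defined by the centralizer of this kernel makes the kernel central. This proves the main theorem.

Corollary 1 follows because $\rho$ lifts to the universal cover. In Corollary 2, property (T) is inherited from $\widetilde{SU}(p,q)$ [BHV], and the statement on $H^2$ is (2.19). The centre has rank one, because $\Gamma$ has finite centre and a finite index subgroup of the centre of $\widetilde\Gamma$ lifts to central elements. $\Box$

## §3. Examples

*I. The case $m=0$.*

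Subsections I and II make sense for $m=0$. The family (2.1) is then
$$x^2=y^3+a_0wy+w^6+b_1w^3+b_0 ,$$
and its members are rational elliptic surfaces. The lattice $H$ is definite of rank three. The group $W$ is generated by $d,s_1,s_2$, and by Step 1 of (2.14) it is the finite reflection group $G(3,3,3)$. The weights $3,3,6$ of $a_0,b_1,b_0$ are the degrees of this group.

*II. A central element of infinite order.*

Fix $v\in V^\circ$, and consider the loop
$$A_u(w)=u^{4N}A(w/u),\qquad B_u(w)=u^{6N}B(w/u),\qquad|u|=1 .$$
It is trivialized by $(x,y,w)\mapsto(u^{3N}x,u^{2N}y,uw)$, so its monodromy is trivial. This map multiplies $\eta_j$ by $u^{j+1-N}$. Hence, up to sign, $\vartheta_v$ makes
$$\sum_{i=0}^{m-1}\big((3i+3-N)-(3i+2-N)\big)=m$$
turns. So $\tilde\rho$ sends the loop to $\pm m\in\mathbb Z\subset\widetilde U$. This shows directly, without (2.18), that $\widetilde\Gamma$ has infinite centre.

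The loop bounds the disc $|u|\le1$, whose centre $x^2=y^3+w^{6N}$ is a bad point of $Y$. The surface $S_0$ avoids this point, and the loop survives in $\pi_1(S)$.
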